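\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cons}[thm]{Construction}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Heegaard genus and the augmentation ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed orientable hyperbolic $3$-manifold and let $d(M)$
be the least number of generators of the augmentation ideal of
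$\C[\pi_1M]$ as a left ideal. We show that $M$ has a generalized
Heegaard splitting in which every level has genus at most $C\,d(M)$,
where $C$ is a universal constant. If $M$ is not Haken, it follows that
\[d(M)\leq g(M)\leq C\,d(M).\]
For these manifolds we also obtain Arnold's conjectured Morse number
bound for Lagrangian intersections in $T^*M$, up to a universal factor.
The same argument bounds the number of relations in any presentation of
a finite dimensional unitary module from below, in terms of its
dimension, its spectral gap and the volume of $M$.
\end{abstract}

A basic question about the Heegaard genus $g(M)$ of a closed orientable
$3$-manifold is how much of it can be seen algebraically. Let
$G=\pi_1(M)$, and let $d(M)$ be the least number of generators of the
left ideal $\ker(\C G\to\C)$. Then
\[d(M)\leq\rank(G)\leq g(M).\]
Examples of M. Boileau and H. Zieschang \cite{BZ} and of T. Li \cite{Li}
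show that the second inequality can be strict. For general groups the
gap in the first can be arbitrarily large, even with integer
coefficients \cite{CGK}. This gap is the source of M. Damian's high
dimensional manifolds whose stable Morse number is smaller than their
Morse number \cite{Da}. It matters because arguments that produce only a
chain complex, such as those of stable Morse theory and Floer theory,
give information about modules and not about generating sets of $G$; see
\cite{OP}.

Our main result is that for hyperbolic $3$-manifolds the module already
controls the topology. A presentation of a left $\C G$-module $V$, with
$b$ generators and $a$ relations, is an exact sequence
$(\C G)^a\to(\C G)^b\to V\to0$. Suppose that $M$ is hyperbolic and that
the trivial module $\C$ has such a presentation. We prove that $M$ has a
generalized Heegaard splitting all of whose levels have genus at most
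\[C\,(a-b+1).\]
The constant $C$ is universal, and there is no hypothesis on the
injectivity radius. One may take $a=d(M)$ and $b=1$. It follows that
\[d(M)\leq g(M)\leq C\,d(M)\]
for every closed orientable irreducible non-Haken $3$-manifold. For the
same manifolds, a Hamiltonian deformation of the zero section of $T^*M$
that meets the zero section transversely does so in at least
$c\,(2g(M)+2)$ points, with $c>0$ universal. The strong form of Arnold's
conjecture asks for $c=1$.

The argument also applies to any finite dimensional unitary
representation $V$ of the fundamental group of a closed orientable
hyperbolic $3$-manifold. Let $\lambda(V)$ be the least eigenvalue of the
Laplacian on those sections of the flat bundle $\End(V)$ over $M$ that
are orthogonal to the identity section. Thus $\lambda(\C)=\lambda_1(M)$.
Every presentation of $V$ satisfies
\[a-b\geq c\,\min\{\lambda(V),1\}\,\dim(V)\,\vol(M).\]
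For irreducible congruence representations of congruence covers of an
arithmetic manifold, this gives the optimal order of growth in both
$\dim(V)$ and $\vol(M)$.

The closest earlier work on modules is that of G. Avramidi and
T. Delzant \cite{AD}. They show that $n$-generated ideals of the group
algebra are free once the injectivity radius exceeds a constant times
$\log((n+1)!)$. Their theorem holds over every field and in every
dimension, and freeness is a stronger conclusion than ours. But the
lower bound it gives for $d(M)$ is less than logarithmic in the volume.
On the side of generating sets, I. Biringer and J. Souto \cite{BS} bound
$g(M)$ in terms of the rank and a lower bound for the injectivity
radius, and M. Zevenbergen \cite{Ze} treats arithmetic manifolds of
bounded rank. Linear growth of the Heegaard genus itself in congruence
covers is due to M. Lackenby \cite{La}.

Our starting point is J. Schultens' genus formula for Haken manifolds
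\cite{Sc} and its algebraic counterpart, R. Weidmann's rank formula
\cite{We}. Both cut an efficient description of $M$ along an
incompressible surface and count what the cutting costs. A non-Haken
manifold has no such surface, so we borrow one. We fix another
hyperbolic manifold that contains a totally geodesic surface, and place
the lifts of this surface at random in the universal cover of $M$. The
counting is done with von Neumann dimension. This way of passing between
two lattices comes from the theory of measure equivalence; see
\cite{Ga}. The cutting of a presentation along a tree follows
F. Waldhausen \cite{Wa}. Part (1) of Lemma \ref{lem:region} is a form of
the classical fact that the Schiffer kernel of a round disk vanishes
\cite{BeS}.

Section 1 collects the tools. In Section 2 a presentation is turned into
a continuous family of spaces of harmonic functions on the random
planes. Section 3 shows that, away from a set of size comparable to
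$a-b$, each of these spaces is locally close to zero or to everything.
Section 4 converts this into a handle decomposition and proves the
results stated above.

\section{Preliminaries}

The genus of a disconnected surface is the sum of the genera of its
components.

\begin{defn}
Consider a handle decomposition of a closed orientable $3$-manifold $M$,
with the handles attached in any order. Its \underline{levels} are the
boundaries of the unions of the first $i$ handles, for $i=1,2,\dots$.
Let $w(M)$ be the least $w$ for which $M$ has a handle decomposition
with all levels of genus at most $w$.
\end{defn}

Grouping consecutive handles turns such a decomposition into a
generalized Heegaard splitting. Thin position gives the following.

\begin{thm}[Scharlemann--Thompson \cite{ST}]\label{thm:ST}
If $M$ is closed, orientable, irreducible and not Haken, then
$g(M)=w(M)$.
\end{thm}

We use the J\o rgensen--Thurston theorem in the form supplied by its
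proof in \cite{KR}.

\begin{thm}\label{thm:JT}
There is a constant $C_0$ such that every closed orientable hyperbolic
$3$-manifold $M$ contains a compact triangulated submanifold $M_0$ with
the following properties. The complement of $M_0$ is the interior of a
union of disjoint solid tori. The injectivity radius of $M$ is at least
$1/C_0$ on $M_0$. Each simplex has diameter at most $1$, and each ball
of radius $1$ meets at most $C_0$ simplices.
\end{thm}

Fix once and for all a closed orientable hyperbolic $3$-manifold
$N=A\cup_\Sigma B$ in which $\Sigma$ is a connected separating totally
geodesic surface. For instance, double a compact orientable hyperbolic
manifold with connected totally geodesic boundary
\cite[Section 3.3]{Th}. Put $\G=PSL_2(\C)$ and write
\[\Gamma=\pi_1(N)=\Gamma_A*_{\Gamma_\Sigma}\Gamma_B<\G .\]
Let $\Pi\subset\mathbb H^3$ be the plane stabilized by $\Gamma_\Sigma$,
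and choose $o\in\Pi$. Distinct $\Gamma$-translates of $\Pi$ are a
positive distance apart. Hence
$\Gamma_\Sigma\cap\gamma\Gamma_\Sigma\gamma^{-1}=1$ for
$\gamma\in\Gamma-\Gamma_\Sigma$. Fix finite symmetric generating sets
$S\subset\Gamma_A\cup\Gamma_B$ of $\Gamma$ and $S_\Sigma$ of
$\Gamma_\Sigma$. Normalize the Haar measure $\mu$ so that
$\Omega=\G/\Gamma$ has measure $1$, and fix a Borel section
$\sigma:\Omega\to\G$ with relatively compact image. The letters $C$ and
$c$ denote positive constants, not always the same. Unless stated
otherwise they depend only on these choices.

\begin{defn}
A \underline{configuration} is a coset $\omega=h\Gamma\in\Omega$. Its
elements are its \underline{vertices}. The left cosets of
$\Gamma_\Sigma$, $\Gamma_A$ and $\Gamma_B$ contained in $\omega$ are its
\underline{walls}, \underline{$A$-regions} and \underline{$B$-regions}.
The plane of the wall $h\Gamma_\Sigma$ is $h\Pi$. The distance between
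vertices $h,h'\in\omega$ is the word length of $h^{-1}h'$ with respect
to $S$.
\end{defn}

Each vertex lies in one wall, and each wall lies in one region of each
type. The regions of $\omega$, joined by its walls, form a copy of the
Bass--Serre tree of $\Gamma$.

For a wall $W$, let $H^\circ_W$ be the Hilbert space of complex harmonic
functions of finite Dirichlet integral on its plane, modulo constants,
with the Dirichlet norm.

\begin{lem}\label{lem:wall}
For a function $\varphi$ on $\Gamma_\Sigma$, put
$D\varphi(\gamma,s)=\varphi(\gamma s)-\varphi(\gamma)$, where
$s\in S_\Sigma$. For a function $f$ on $\Pi$, define $Df$ using the
function $\gamma\mapsto f(\gamma o)$. Then
$D:H^\circ_{\Gamma_\Sigma}\to\ell^2(\Gamma_\Sigma\times S_\Sigma)$ is
bounded. If $f\in H^\circ_{\Gamma_\Sigma}$ and $Df$ lies in the closure
of $D(\ell^2\Gamma_\Sigma)$, then $f$ is constant.
\end{lem}

\begin{proof}
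For harmonic $f$, the value of $|\nabla f|^2$ at a point is at most a
constant times its integral over the unit disk about that point. This
gives boundedness, and it shows that $|\nabla f|\to0$ at infinity. Since
$\Gamma_\Sigma$ is not amenable, $D(\ell^2\Gamma_\Sigma)$ is closed. If
$Df$ lies in it, then after subtracting a constant $f(\gamma o)$ is
square summable. So $f\to0$ at infinity, and $f=0$ by the maximum
principle.
\end{proof}

Let $R$ be a region. The planes of its walls bound a convex subset of
$\mathbb H^3$, and beyond the plane of $W\subset R$ lies an open round
disk $\Delta_W\subset S^2$. These disks have disjoint closures. Their
union is the domain of discontinuity of a conjugate of $\Gamma_A$ or
$\Gamma_B$, so it has full measure \cite{Ah}. Orthogonal projection
identifies $\Delta_W$ conformally with the plane of $W$. Thus
$f\mapsto df$ identifies $\bigoplus_{W\subset R}H^\circ_W$ with the
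space of square integrable $1$-forms on $S^2$ that are closed and
coclosed on every $\Delta_W$.

\begin{defn}
Let $H^\circ_R\subset\bigoplus_{W\subset R}H^\circ_W$ be the closed
subspace of those forms that equal $dF$ for some $F$ in the Sobolev
space $W^{1,2}(S^2)$. For a vertex $h$ in a wall $W\subset R$, write
$F(h)$ for the value of $F$ at the point of $\Delta_W$ that projects to
$ho$. Let $P_R$ be the orthogonal projection onto $H^\circ_R$. Put
$J_R=2P_R-1$, and denote its blocks by
$J_{W'W}:H^\circ_W\to H^\circ_{W'}$.
\end{defn}

\begin{lem}\label{lem:region}
Let $\tau_W$ be the inversion in $\partial\Delta_W$.
\begin{enumerate}
\item[(1)] $J_{WW}=0$.
\item[(2)] If $W'\neq W$, then $J_{W'W}f=f\circ\tau_W|_{\Delta_{W'}}$.
\item[(3)] Suppose $R$ is an $A$-region and $s\in\Gamma_A$. There is a
constant $C_s$ such that every $dF\in H^\circ_R$ satisfies
\[\sum_{h\in R}|F(hs)-F(h)|^2\leq C_s\|dF\|^2.\]
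The same holds with $B$ in place of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the orthogonal projection of all square integrable $1$-forms
on $S^2$ onto the exact ones. The orthogonal complement of
$\bigoplus H^\circ_W$ is the closed span of the forms $d\varphi$ and
$*d\varphi$, with $\varphi$ smooth and compactly supported in some
$\Delta_W$. Now $P$ fixes the former and kills the latter. So $P$
preserves $\bigoplus H^\circ_W$, and there it equals $P_R$.

Let $f\in H^\circ_W$. Let $\alpha$ be the form $df$ on $\Delta_W$, and
let $\alpha'$ be the form $d(f\circ\tau_W)$ on the complementary disk,
each extended by zero. Then $\alpha+\alpha'$ is exact, being the
differential of the even reflection of $f$. For smooth $\varphi$ on
$S^2$, conformal invariance gives
\[\langle\alpha-\alpha',d\varphi\rangle=
\int_{\Delta_W}\langle df,d(\varphi-\varphi\circ\tau_W)\rangle=0,\]
because $f$ is harmonic and $\varphi-\varphi\circ\tau_W$ vanishes on
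$\partial\Delta_W$. Hence $P\alpha=\frac12(\alpha+\alpha')$ and
$J_R\alpha=\alpha'$. This proves (1) and (2).

For (3) we may take $R=\Gamma_A$. By \cite{Ha} there is a function
$\eta\geq0$ with $\|\eta\|_{L^2}\leq C\|dF\|$ such that
\[|F(\zeta)-F(\zeta')|\leq|\zeta-\zeta'|\,(\eta(\zeta)+\eta(\zeta'))\]
for all $\zeta,\zeta'$ outside a null subset of $S^2$. Let $O$ be a
small closed round disk in $\Delta_{\Gamma_\Sigma}$, centered at the
point that projects to $o$, whose $\Gamma_A$-translates are disjoint. By
the mean value property, $F(\gamma)$ is the average of $F\circ\gamma$
over $O$.

In the ball model,
$|\gamma'(\zeta)|=r_\gamma/|\gamma^{-1}(0)-\zeta|^2$, where
$r_\gamma=1-|\gamma^{-1}(0)|^2$. The orbit $\Gamma_A(0)$ does not
accumulate on $O\cup sO$. So on this set $|\gamma'|$ is comparable to
$r_\gamma$, uniformly in $\gamma\in\Gamma_A$. The identity
$|\gamma\zeta-\gamma\zeta'|^2=|\gamma'(\zeta)||\gamma'(\zeta')|
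|\zeta-\zeta'|^2$ then gives
$|\gamma s\zeta-\gamma\zeta|\leq C_sr_\gamma$ for $\zeta\in O$.
Therefore
\[|F(\gamma s)-F(\gamma)|^2\leq
C_s\int_Or_\gamma^2\left(\eta(\gamma s\zeta)^2+\eta(\gamma\zeta)^2\right)
\leq C_s\left(\int_{\gamma sO}\eta^2+\int_{\gamma O}\eta^2\right).\]
Now sum over $\gamma\in\Gamma_A$.
\end{proof}

The next lemma is a standard kind of spectral transfer; compare
\cite{Sh}. We include the proof because we need a linear estimate that
is uniform over all representations.

\begin{lem}\label{lem:gap}
For each compact set $\Xi\subset\G$ there is a constant $C_\Xi$ such
that, for every unitary representation $\pi$ of $\G$ and every vector
$u$,
\[\sup_{k\in\Xi}\|\pi(k)u-u\|\leq C_\Xi\max_{s\in S}\|\pi(s)u-u\|.\]
\end{lem}

\begin{proof}
The space $L^2_0(\Omega)$ of functions of mean zero is the sum of a
tempered representation and finitely many complementary series
representations. So some tensor power $L^2_0(\Omega)^{\otimes m}$ is
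tempered \cite{CHH}. By Fell's absorption principle,
$(\pi\otimes L^2_0(\Omega))^{\otimes m}$ is tempered for every $\pi$.
Since $\G$ is not amenable, there are a compact set $\Xi_0$ and a number
$c>0$ such that every unit vector of a tempered representation is moved
at least $c$ by some element of $\Xi_0$. Hence every unit vector of
$\pi\otimes L^2_0(\Omega)$ is moved at least $c/m$ by some element of
$\Xi_0$.

Enlarge $\Xi$ so that it contains $\Xi_0$ and $\sigma(\Omega)$. Put
$\epsilon=\max_s\|\pi(s)u-u\|$, and define $U\in\pi\otimes L^2(\Omega)$
by $U(\omega)=\pi(\sigma(\omega))u$. For $k\in\Xi$,
\[(kU)(\omega)=\pi(k)U(k^{-1}\omega)=\pi(\sigma(\omega))\pi(\gamma)u,\]
where $\gamma=\sigma(\omega)^{-1}k\sigma(k^{-1}\omega)$ lies in a fixed
finite subset of $\Gamma$. So $\|kU-U\|\leq C_\Xi\epsilon$. Let $v$ be
the mean of $U$. Then $\|\pi(k)v-v\|\leq C_\Xi\epsilon$ for $k\in\Xi$,
and $\|U-v\|\leq C_\Xi\epsilon$ by the first paragraph. In particular
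$\|\pi(k)u-v\|\leq C_\Xi\epsilon$ for some $k\in\sigma(\Omega)$. Hence
$\|u-v\|\leq C_\Xi\epsilon$, and the lemma follows.
\end{proof}

From now on $M=G\backslash\mathbb H^3$ is a closed orientable hyperbolic
$3$-manifold and $V$ is a nonzero finite dimensional unitary
representation of $G$. Put $Y=G\backslash\G$, so that
$\mu(Y)=\vol(M)/\vol(N)$. The group $G$ acts on vertices, walls, regions
and configurations by left multiplication.

\begin{defn}
A \underline{family of cells} is a standard Borel $G$-space $E$ with an
equivariant Borel map $\loc:E\to\G$ whose fibers have bounded
cardinality. Its \underline{mass} is
$|E|=\int_Y\#\loc^{-1}(h)\,d\mu(h)$. We write $\ell^2(E)$ for the field
of Hilbert spaces $\ell^2(\loc^{-1}(\omega))$, $\omega\in\Omega$.
\end{defn}

Operators between such fields are understood to be measurable,
$G$-equivariant and uniformly bounded. Subspaces are measurable,
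equivariant and closed. We ignore null sets. The formula
\[\tr(T)=\int_Y\ \sum_{\loc(e)=h}\langle Te,e\rangle\,d\mu(h)\]
defines a finite faithful normal trace, namely that of a corner of a
matrix algebra over $L^\infty(Y)\rtimes\Gamma$. The dimension of a
subspace is the trace of the projection onto it, and the rank of an
operator is the dimension of the closure of its image. We use that
$\dim\ell^2(E)=|E|$, that dimension is monotone and additive, and that
the rank--nullity formula holds. See \cite{Ga} or \cite{Lu}. The
ordinary trace and Hilbert--Schmidt norm are written $\Tr$ and
$\|\cdot\|_\HS$.

Put $H_W=H^\circ_W\otimes V$, and let $H$ be the field
$\bigoplus_{W\subset\omega}H_W$, with $G$ acting on both tensor factors.
For $\xi\in H^\circ_W$ define $\iota(\xi):V\to H_W$ by
$v\mapsto\xi\otimes v$. The operator $D$ of Lemma \ref{lem:wall} is
injective, so its polar decomposition embeds $H^\circ_{\Gamma_\Sigma}$
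isometrically and equivariantly in
$\ell^2(\Gamma_\Sigma\times S_\Sigma)$. Thus there are vectors
$\theta_s\in H^\circ_{\Gamma_\Sigma}$, $s\in S_\Sigma$, whose
$\Gamma_\Sigma$-translates form a Parseval frame. After choosing an
orthonormal basis of $V$ at each vertex, equivariantly, we may regard
$H$ as a subspace of $\ell^2$ of a family of cells. For an operator $T$
on $H$ this gives
\begin{equation}\label{eq:trace}
\tr(T)=\sum_{s\in S_\Sigma}\int_Y
\Tr\big(\iota(h\theta_s)^*\,T\,\iota(h\theta_s)\big)\,d\mu(h).
\end{equation}
In particular $\tr(T)$ depends only on the diagonal blocks $T_{WW}$.

Let $H_A\subset H$ be the sum of the spaces $H^\circ_R\otimes V$ over
all $A$-regions. Let $P_A$ be the projection onto $H_A$, and put
$J_A=2P_A-1$. Define $H_B$, $P_B$ and $J_B$ in the same way. By Lemma
\ref{lem:region}(1),
\begin{equation}\label{eq:half}
\dim H_A=\dim H_B=\tfrac12\dim H.
\end{equation}

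\section{The Construction}

Fix a presentation of $V$ with $b$ generators and $a$ relations, and put
\[n=a-b.\]
The dual $V^*$ is the complex conjugate of $V$, so it has a presentation
of the same size. We work with the latter. Let $e_1,\dots,e_b$ be the
basis of $(\C G)^b$, let $\ell:(\C G)^b\to V^*$ be the surjection, and
let $r_1,\dots,r_a$ generate its kernel. In this section ``bounded''
means bounded in terms of $M$, $V$ and the presentation. These bounds
serve only to make certain operators bounded. They do not enter any
estimate.

\begin{defn}
A \underline{labelled complex} consists of a family of $0$-cells and a
family of $1$-cells, together with the following Borel equivariant data.
Each $0$-cell $x$ has a \underline{label} $\ell(x)\in V^*$, and $\ell$
is extended linearly. Each $1$-cell $y$ has a boundary $\partial y$,
which is a finite linear combination of $0$-cells in the same
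configuration and satisfies $\ell(\partial y)=0$. The labels, the
coefficients, and the distances from $y$ to the terms of $\partial y$
are required to be bounded.

The complex is \underline{split} if each $1$-cell $y$ is assigned a type
$A$, $B$ or $\Sigma$ so that all terms of $\partial y$ are located in
the $A$-region, the $B$-region or the wall, respectively, that contains
$\loc(y)$. A finite $1$-chain \underline{lies in} a region $R$ if each
of its terms is located in $R$ and has either type $\Sigma$ or the type
of $R$.
\end{defn}

\begin{cons}\label{cons:main}
There is an increasing family $X_t$, $0\leq t\leq1$, of split labelled
complexes with the following properties.
\begin{enumerate}
\item[(1)] The family $E_0$ of $0$-cells, and the families $E_A$ and
$E_B$ of $1$-cells of types $A$ and $B$, do not depend on $t$. They
satisfy $|E_A|+|E_B|=|E_0|+n$.
\item[(2)] The family $E_\Sigma(t)$ of $1$-cells of type $\Sigma$ is
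empty for $t=0$, and its mass is continuous in $t$.
\item[(3)] In each configuration, every finite $0$-chain with label $0$
bounds a finite $1$-chain of $X_0$.
\item[(4)] At each vertex $h$ there are $0$-cells whose labels form an
orthonormal basis of $V^*$. Write $[h,\varepsilon]$ for the combination
of these cells with label $\varepsilon$. For each $\varepsilon$ in this
basis and each $s\in S_\Sigma$, there is a cell of $E_\Sigma(1)$ with
boundary $[hs,\varepsilon]-[h,\varepsilon]$.
\item[(5)] Each cell of $E_\Sigma(1)$ has a depth, which is a bounded
nonnegative integer. For each $y\in E_\Sigma(t)$ there is a finite chain
$y'$ of $X_t$ such that $y-y'$ is a cycle that lies in one region, and
all terms of $y'$ of type $\Sigma$ are deeper than $y$.
\end{enumerate}
\end{cons}

\noindent{\it Step 1: Placing the presentation.}
Let $\omega$ be a configuration. For each $g\in G$, place at the vertex
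$g\sigma(g^{-1}\omega)\in\omega$ the $0$-cells $ge_1,\dots,ge_b$, with
labels $\ell(ge_j)$. At the same vertex place $1$-cells with boundaries
$gr_1,\dots,gr_a$. Since $\mu(\sigma(\Omega))=1$, these families have
masses $b$ and $a$. In every configuration the resulting chain complex
is the given presentation, so (3) holds.

Choose an equivariant Borel map $\kappa:\G\to G$ such that
$\kappa(h)^{-1}h$ stays in a compact set. Choose an orthonormal basis
$\{\varepsilon_j\}$ of $V^*$ and lifts
$\tilde\varepsilon_j\in(\C G)^b$. At each vertex $h$ and for each $j$,
add a $0$-cell with label $\kappa(h)\varepsilon_j$ and a $1$-cell with
boundary
\[[h,\kappa(h)\varepsilon_j]-\kappa(h)\tilde\varepsilon_j.\]
This adds the same mass in each dimension and preserves (3). All
distances involved are bounded, because a compact subset of $\G$ meets
$\Gamma$ in a finite set.

\medskip
\noindent{\it Step 2: Splitting.}
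Fix a word in $S$ for each element of $\Gamma$. For each $1$-cell $y$
and each term $x$ of $\partial y$, this gives a path from $\loc(x)$ to
$\loc(y)$. At each vertex of the path after the first, add a $0$-cell
with label $\ell(x)$. Also add there a $1$-cell whose boundary is the
difference between this $0$-cell and its predecessor. Give it type $A$
if the corresponding letter lies in $\Gamma_A$, and type $B$ otherwise.
Replace $x$ in $\partial y$ by the last $0$-cell of the path. All terms
of $\partial y$ are now located at $\loc(y)$, and we give $y$ type $A$.

Again we have added the same mass in each dimension. Each old boundary
is the boundary of a new chain of bounded size, and each new $0$-cell is
homologous to an old one. So the resulting split complex $X_0$ satisfies
(1) and (3).

\medskip
\noindent{\it Step 3: Filling in the walls.}
Fix a vertex $h$, a generator $s\in S_\Sigma$ and an index $j$. By (3)
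there is a finite chain $z$ of $X_0$ with
\[\partial z=[hs,\kappa(h)\varepsilon_j]-[h,\kappa(h)\varepsilon_j].\]
We may choose $z$ in a Borel equivariant way, with bounded coefficients
and within bounded distance of $h$. Indeed, $\kappa(h)^{-1}\kappa(hs)$
takes finitely many values. So the $1$-cells added at the end of Step 1
convert the right hand side into $\kappa(h)$ times one of finitely many
elements of $\ker\ell\subset(\C G)^b$. We express each of these, once
and for all, in terms of the $r_i$.

Root the tree of regions at the $A$-region $R_0$ containing $h$. For a
region $R$, let $z_R$ be the part of $z$ that lies in $R$. For a wall
$W$, let $z_W$ be the sum of the $z_R$ over the regions that $W$
separates from $R_0$. We claim that $\partial z_W$ is supported in $W$.
A $0$-cell in another wall $W'$ can occur in $\partial z_R$ only for the
two regions containing $W'$. If neither is beyond $W$, its coefficient
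in $\partial z_W$ is zero. Otherwise both are, and this coefficient
equals its coefficient in $\partial z$. That is zero too, since
$\partial z$ is supported in a wall of $R_0$.

Whenever $\partial z_W\neq0$, add a cell $y_W$ of type $\Sigma$ with
$\partial y_W=\partial z_W$, located at one of the terms of this
boundary. Its depth is the distance in the tree from $R_0$ to the region
just beyond $W$. When $\partial z_W=0$, put $y_W=0$. Finally add at $h$
a cell $y$ of type $\Sigma$ and depth $0$ with $\partial y=\partial z$.
If $R$ is the region just beyond $W$, then
\[y_W-z_R-\sum_{W'\subset R,\ W'\neq W}y_{W'}
\qquad\mbox{and}\qquad
y-z_{R_0}-\sum_{W'\subset R_0}y_{W'}\]
are cycles that lie in $R$ and in $R_0$, respectively. Do this for all
triples $(h,s,j)$, using separate cells for separate triples. The result
is $X_1$, and it satisfies (4).

\medskip
\noindent{\it Step 4: Interpolating.}
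Add the cells of type $\Sigma$ to $X_0$ in order of decreasing depth.
The cells of one depth, modulo $G$, form a finite measure space without
atoms. So they can be added gradually, with continuously increasing
mass. This defines $X_t$. Property (2) is immediate, and the cycles in
Step 3 give (5). This completes the construction.

\medskip
We now pair these complexes with harmonic functions. The transpose of
$\partial$ gives operators $\delta_A$, $\delta_B$, $\delta_\Sigma$ from
$\ell^2(E_0)$ to $\ell^2(E_A)$, $\ell^2(E_B)$, $\ell^2(E_\Sigma(t))$.
Suppose $\partial y=\sum_ic_ix_i$ and $F$ is a $V$-valued function
defined at the vertices $\loc(x_i)$. The \underline{period} of $F$ on
$y$ is
\[\sum_ic_i\,\ell(x_i)\big(F(\loc(x_i))\big).\]
Since $\ell(\partial y)=0$, it does not change when a constant is added
to $F$. An element of $H$ gives a function on the vertices of each wall,
up to a constant. An element of $H_A$ or $H_B$ gives a function on the
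vertices of each region of that type, up to a constant. Taking periods
therefore defines maps
\[\pi_\Sigma:H\to\ell^2(E_\Sigma(t)),\qquad
\pi_A:H_A\to\ell^2(E_A),\qquad\pi_B:H_B\to\ell^2(E_B).\]
They are bounded, by Lemma \ref{lem:wall} and Lemma
\ref{lem:region}(3).

\begin{defn}
Let $K_t\subset H$ be the subspace of all $f$ for which $\pi_\Sigma f$
lies in the closure of the image of $\delta_\Sigma$ in
$\ell^2(E_\Sigma(t))$.
\end{defn}

Write $\pi_\Sigma+\delta_\Sigma$ for the operator
$(f,\varphi)\mapsto\pi_\Sigma f+\delta_\Sigma\varphi$ on
$H\oplus\ell^2(E_0)$. The rank--nullity formula gives
\begin{equation}\label{eq:rank}
\rank(\pi_\Sigma+\delta_\Sigma)=\rank(\delta_\Sigma)+\dim H-\dim K_t.
\end{equation}

\begin{lem}\label{lem:flag}
Each $K_t$ is the orthogonal sum of its intersections with the spaces
$H_W$. The family $K_t$ decreases from $K_0=H$ to $K_1=0$, and
$\dim K_t$ is continuous in $t$.
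\end{lem}

\begin{proof}
The operators $\pi_\Sigma$ and $\delta_\Sigma$ are direct sums over the
walls, which gives the first assertion. The family decreases because
$E_\Sigma(t)$ increases, and $K_0=H$ because $E_\Sigma(0)$ is empty.

Let $f\in K_1$. A cochain $\varphi\in\ell^2(E_0)$ determines a square
summable $V$-valued function $\hat\varphi$ on the vertices by
$\varepsilon(\hat\varphi(h))=\varphi([h,\varepsilon])$. On the cells in
property (4), $\delta_\Sigma\varphi$ records $D\hat\varphi$ and
$\pi_\Sigma f$ records $Df$, in orthonormal coordinates. So on every
wall $Df$ is a limit of functions $D\hat\varphi$. By Lemma
\ref{lem:wall}, $f=0$ in $H$.

When $t$ increases, each of the two ranks in (\ref{eq:rank}) changes by
at most the mass of the added cells. This gives continuity.
\end{proof}

\begin{lem}[The Count]\label{lem:count}
For every $t$,
\[\dim K_t-\dim(K_t\cap H_A)-\dim(K_t\cap H_B)\leq n.\]
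\end{lem}

\begin{proof}
Put $K=K_t$, $m=|E_0|$ and $\nu=\rank(\delta_\Sigma)$. Let $Z$ be the
space of all
\[(\alpha,\beta,\varphi,\psi)\in
H_A\oplus H_B\oplus\ell^2(E_0)\oplus\ell^2(E_0)\]
such that
$\pi_\Sigma\alpha+\delta_\Sigma\varphi=\pi_\Sigma\beta+\delta_\Sigma\psi$.
By (\ref{eq:half}) and (\ref{eq:rank}),
\[\dim Z\geq(\dim H+2m)-(\nu+\dim H-\dim K)=\dim K+2m-\nu.\]
Define $\Theta:Z\to\ell^2(E_A)\oplus\ell^2(E_B)$ by
\[\Theta(\alpha,\beta,\varphi,\psi)=
(\pi_A\alpha+\delta_A\varphi,\ \pi_B\beta+\delta_B\psi).\]
Its target has dimension $m+n$, by property (1). Hence
\begin{equation}\label{eq:lower}
\dim\ker\Theta\geq\dim K+m-\nu-n.
\end{equation}

An element of $Z$ defines a $1$-cochain on $X_t$. On $E_A\cup E_B$ it is
given by $\Theta$, and on $E_\Sigma(t)$ it is
$\pi_\Sigma\alpha+\delta_\Sigma\varphi$. On chains that lie in an
$A$-region $R$, this cochain is the coboundary of
\[x\mapsto\ell(x)\big(F(\loc(x))\big)+\varphi(x),\]
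where $dF$ is the component of $\alpha$ in $R$. So it vanishes on every
finite cycle that lies in $R$. By the definition of $Z$, the same holds
for $B$-regions, using $\beta$ and $\psi$.

Suppose now that the element lies in $\ker\Theta$. By property (5) and
downward induction on depth, the cochain vanishes on $E_\Sigma(t)$ as
well. Thus $\pi_\Sigma\alpha=-\delta_\Sigma\varphi$ and
$\pi_\Sigma\beta=-\delta_\Sigma\psi$. So projection to the first two
coordinates maps $\ker\Theta$ into $(K\cap H_A)\oplus(K\cap H_B)$. The
kernel of this projection is $N_A\oplus N_B$, where
\[N_A=\ker\delta_A\cap\ker\delta_\Sigma,\qquad
N_B=\ker\delta_B\cap\ker\delta_\Sigma.\]

By property (3), a cochain in $N_A\cap N_B$ has the form
$x\mapsto\ell(x)(v)$ for some $v\in V$. By property (4), it is square
summable only if $v=0$. So $N_A\oplus N_B$ injects into
$\ker\delta_\Sigma$, which has dimension $m-\nu$. Therefore
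\[\dim\ker\Theta\leq\dim(K\cap H_A)+\dim(K\cap H_B)+m-\nu.\]
Together with (\ref{eq:lower}), this proves the lemma.
\end{proof}

\section{How much does one wall know about the next?}

Let $p_t$ be the projection onto $K_t$ and put $q_t=1-p_t$. By Lemma
\ref{lem:flag} these projections are block diagonal with respect to the
walls. We first show that they nearly intertwine the operators
$J_{W'W}$. We omit the subscript $t$ until it is needed.

\begin{lem}\label{lem:comm}
Write $\|T\|_2^2=\tr(T^*T)$. Then
\[\|[q,J_A]\|_2^2+\|[q,J_B]\|_2^2\leq8n.\]
In particular $n\geq0$.
\end{lem}

\begin{proof}
Put $J=J_A$. The diagonal blocks of $pJp$ vanish, so $\tr(pJp)=0$. Since
$J$ is a self-adjoint involution,
\[\|[q,J]\|_2^2=\|[p,J]\|_2^2=2\tr(p)-2\tr(pJpJ).\]
The positive operator $pP_Ap=\frac12(p+pJp)$ is the identity on
$K\cap H_A$. Hence
\[\dim(K\cap H_A)\leq\tr\big((pP_Ap)^2\big)
=\tfrac14\big(\tr(p)+\tr(pJpJ)\big)
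=\tfrac12\dim K-\tfrac18\|[q,J]\|_2^2.\]
Add the corresponding inequality for $B$ and apply Lemma
\ref{lem:count}.
\end{proof}

\begin{defn}
Let $W,W'$ be walls of the configuration $\Gamma$, and let
$T:H^\circ_W\to H^\circ_{W'}$ be a bounded linear map. For $h\in\G$ put
$T^h=(hTh^{-1})\otimes1_V:H_{hW}\to H_{hW'}$. The \underline{defect} of
$T$ is
\[\Big(\int_Y\|qT^h-T^hq\|_\HS^2\,d\mu(h)\Big)^{1/2}.\]
We call $T$ \underline{controlled} if its defect is at most
$C_T\sqrt n$, for a constant $C_T$ that is independent of $M$, $V$, the
presentation and $t$.
\end{defn}

Linear combinations, compositions and adjoints of controlled maps are
controlled. If $T$ is controlled, compact and self-adjoint, then so is
the projection $e$ onto the eigenspace of a nonzero eigenvalue. Indeed,
in an eigenbasis each matrix entry of $[q,e^h]$ is at most the
corresponding entry of $[q,T^h]$, in absolute value, divided by the
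distance from that eigenvalue to the rest of the spectrum.

\begin{lem}\label{lem:blocks}
If $W\neq W'$ are walls in one region of $\Gamma$, then $J_{W'W}$ is
controlled.
\end{lem}

\begin{proof}
Since $\mu$ is right invariant, we may assume that $W=\Gamma_\Sigma$ and
$W'=\gamma\Gamma_\Sigma$. The walls $\beta W'$, $\beta\in\Gamma_\Sigma$,
are distinct, because
$\Gamma_\Sigma\cap\gamma\Gamma_\Sigma\gamma^{-1}=1$. So for any operator
$T$ on $H$, formula (\ref{eq:trace}) gives
\begin{align*}
\|T\|_2^2&\geq\sum_{s\in S_\Sigma}\sum_{\beta\in\Gamma_\Sigma}\int_Y
\|T_{h\beta W',hW}\,\iota(h\theta_s)\|_\HS^2\,d\mu(h)\\
&=\sum_{s\in S_\Sigma}\sum_{\beta\in\Gamma_\Sigma}\int_Y
\|T_{hW',hW}\,\iota(h\beta^{-1}\theta_s)\|_\HS^2\,d\mu(h)
=\int_Y\|T_{hW',hW}\|_\HS^2\,d\mu(h).
\end{align*}
Here we substituted $h\beta^{-1}$ for $h$ and then used the Parseval
frame. Take $T=[q,J_A]$ or $T=[q,J_B]$ and apply Lemma \ref{lem:comm}.
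\end{proof}

A \underline{foot} is an endpoint of the common perpendicular between
the planes of two walls in one region of $\Gamma$. Orient the plane of
each wall by means of the disk $\Delta_W$ determined by its $A$-region.
For a foot $x$ in the plane of $W$, identify this plane with the unit
disk so that $x=0$. The functions $z$ and $\bar z$ then span orthogonal
lines $L_x^+$ and $L_x^-$ in $H^\circ_W$. The collection of all these
lines is $\Gamma$-invariant.

\begin{lem}\label{lem:lines}
Let $\xi$ and $\xi'$ be unit vectors, each in one of the lines
$L_x^\pm$. Then the rank one map
$f\mapsto\langle f,\xi\rangle\xi'$ is controlled.
\end{lem}

\begin{proof}
Let $x$ and $x'$ be the endpoints of the common perpendicular for walls
$W$ and $W'$ in one region. Choose a coordinate on $S^2$ in which the
disks of this region are $\Delta_W=\{|z|<1\}$ and
$\Delta_{W'}=\{|z|>1/\rho\}$, with $0<\rho<1$. Then $0$ and $\infty$
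project to $x$ and $x'$, and $\zeta=1/(\rho z)$ identifies $\Delta_{W'}$
with the unit disk. By Lemma \ref{lem:region}(2),
\begin{equation}\label{eq:J}
J_{W'W}(z^m)=\rho^m\bar\zeta^{\,m},\qquad
J_{W'W}(\bar z^m)=\rho^m\zeta^m\qquad(m\geq1).
\end{equation}
So $J_{W'W}^*J_{W'W}$ is compact, and the eigenspace of its largest
eigenvalue is $L_x^+\oplus L_x^-$. By Lemma \ref{lem:blocks}, the
projection $e_x$ onto this space is controlled.

Now identify the oriented plane of $W$ with the unit disk so that $x=0$.
For another foot $y$ in this plane, $L_y^+$ is spanned by the
holomorphic function with derivative $(1-\bar yz)^{-2}$. This derivative
is a multiple of the Bergman kernel. So the inner product of the
functions for $y$ and $y'$ is a positive multiple of
$(1-\bar yy')^{-2}$, and in particular it is never zero. The lines
$L_y^-$ are the complex conjugates. Holomorphic functions are orthogonal
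to antiholomorphic ones.

The set of feet in this plane is invariant under a cocompact group. So
there are feet $y,y'$ such that $0,y,y'$ do not lie on a geodesic. Then
$1-\bar yy'$ is not real and has positive real part, so its square is
not real. Hence $e_xe_ye_{y'}e_x$ acts on $L_x^+$ by a number that is
not real, and on $L_x^-$ by its conjugate. The projections onto $L_x^+$
and $L_x^-$ are linear combinations of this map and $e_x$. So they are
controlled.

Call two of our lines equivalent if the rank one maps between them are
controlled. By what we have just shown, this is an equivalence relation.
Composing projections shows that $L_x^+$ is equivalent to $L_y^+$, and
$L_x^-$ to $L_y^-$, for any two feet in one plane. By (\ref{eq:J}), the
lines of either sign for $W$ are equivalent to the lines of the opposite
sign for $W'$. Passing around three walls of one region shows that the
two signs for one wall are equivalent. The tree of regions is connected,
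so all the lines are equivalent.
\end{proof}

Let $\mathcal E$ be the Hilbert space of measurable maps
$u:\G\to\End(V)$ with $u(gh)=g\,u(h)\,g^{-1}$ for $g\in G$ and
\[\|u\|^2=\int_Y\|u(h)\|_\HS^2\,d\mu(h)<\infty.\]
The group $\G$ acts unitarily on $\mathcal E$ by $(ku)(h)=u(hk)$.

\begin{prop}\label{prop:path}
There is a continuous nondecreasing path of self-adjoint elements
$u_t\in\mathcal E$, with $u_0=0$ and $u_1=1$, such that for all $t$
\[\int_Y\Tr(u_t-u_t^2)\,d\mu\leq Cn,\]
and, for each compact set $\Xi\subset\G$,
\[\sup_{k\in\Xi}\|ku_t-u_t\|^2\leq C_\Xi\,n.\]
The constants are independent of $M$, $V$ and the presentation.
\end{prop}

\begin{proof}
Fix a foot $x\in\Pi$ and a unit vector $\xi\in L_x^+$. Put
\[u_t(h)=\iota(h\xi)^*\,q_t\,\iota(h\xi).\]
By Lemma \ref{lem:flag}, $u_t$ increases from $0$ to $1$. Suppose that
$t_i\to t$ monotonically. In each configuration $q_{t_i}$ converges
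strongly to a projection comparable with $q_t$. The limit has the same
trace as $q_t$, so it equals $q_t$ almost everywhere. By dominated
convergence $u_{t_i}\to u_t$ in $\mathcal E$.

The square of the defect of the projection onto $\xi$ is
$2\int_Y\Tr(u_t-u_t^2)\,d\mu$. So Lemma \ref{lem:lines} gives the first
inequality. For $s\in S$, let $Tf=\langle f,\xi\rangle s\xi$. Then
$T^h=\iota(hs\xi)\iota(h\xi)^*$, and
\[\iota(hs\xi)^*\,(q_tT^h-T^hq_t)\,\iota(h\xi)=u_t(hs)-u_t(h).\]
By Lemma \ref{lem:lines}, $\|su_t-u_t\|^2\leq Cn$ for all $s\in S$.
Lemma \ref{lem:gap} gives the second inequality.
\end{proof}

\section{From the algebra back to the manifold}

The auxiliary manifold $N$ has now served its purpose. Everything below
follows from Proposition \ref{prop:path}.

\begin{thm}[The Main Theorem]\label{thm:main}
There is a constant $C$ with the following property. Let $M$ be a closed
orientable hyperbolic $3$-manifold. If the trivial $\C[\pi_1M]$-module
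$\C$ has a presentation with $b$ generators and $a$ relations, then
\[w(M)\leq C\,(a-b+1).\]
In particular $w(M)\leq C\,d(M)$.
\end{thm}

\begin{proof}
Take $V=\C$, so that $u_t$ is a function from the frame bundle $Y$ of
$M$ to $[0,1]$. Let $M_0$ be as in Theorem \ref{thm:JT}. In this proof,
vertices and edges are those of the triangulation of $M_0$.

For a vertex $v$, let $O_v\subset Y$ be the set of frames based within
distance $1$ of $v$. Then $\mu(O_v)\geq c$, and each frame lies in at
most $C$ of these sets. Let $m_v(t)$ be the mean of $u_t$ over $O_v$. It
is a continuous nondecreasing function of $t$ with $m_v(0)=0$ and
$m_v(1)=1$.

Let $\Xi$ be the set of elements of $\G$ that move $o$ a distance at
most $3$. Suppose that $v$ and $v'$ are equal or adjacent. Then
$O_{v'}\subset h\Xi$ for each $h\in O_v$. So the mean of
$|u_t(h)-u_t(h')|^2$ over $O_v\times O_{v'}$ is at most
\[C\int_{O_v}\int_\Xi|u_t(hk)-u_t(h)|^2\,d\mu(k)\,d\mu(h).\]
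This mean bounds $|m_v-m_{v'}|^2$. When $v=v'$, it bounds the variance
of $u_t$ on $O_v$. Moreover $m_v(1-m_v)$ is the sum of this variance and
the mean of $u_t-u_t^2$ over $O_v$. Summing and applying Proposition
\ref{prop:path}, we find that for all $t$
\begin{equation}\label{eq:energy}
\sum_vm_v(1-m_v)+\sum_{\mbox{\scriptsize edges }vv'}|m_v-m_{v'}|^2
\leq Cn.
\end{equation}

For each $v$ choose a time at which $m_v=\frac12$, and list the vertices
as $v_1,v_2,\dots$ in the order of these times. Fix $i$, and call an
edge cut if exactly one of its endpoints is among $v_1,\dots,v_i$. At
the time chosen for $v_i$, each cut edge has endpoints $v,v'$ with
$m_v\geq\frac12\geq m_{v'}$. If $m_v\leq\frac34$, then
$m_v(1-m_v)\geq\frac3{16}$. Otherwise $|m_v-m_{v'}|^2\geq\frac1{16}$.
Since the valence is bounded, (\ref{eq:energy}) shows that there are at
most $Cn$ cut edges.

The dual cell of a vertex is its closed star in the barycentric
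subdivision. Let $U_i$ be the union of the dual cells of
$v_1,\dots,v_i$, together with each complementary solid torus whose
whole boundary lies in this union. These submanifolds increase from
$U_0=\emptyset$ to $M$.

We have $\partial U_i=F\cup F'$, where $F$ is the union of the $2$-cells
dual to cut edges and $F'$ is a subsurface of $\partial M_0$. The
surface $F$ consists of at most $Cn$ polygons, each with at most $C$
sides. So its genus and its number of boundary components are at most
$Cn$. Each torus that meets $F'$ contains a cut edge and contributes at
most $1$ to the genus of $F'$. Hence $\partial U_i$ has genus at most
$Cn$.

To obtain $U_i$ from $U_{i-1}$ we attach a ball along a subsurface of
its boundary with at most $C$ boundary components. This takes at most
$C$ handles. We then fill in at most one solid torus, with a $2$-handle
and a $3$-handle. A handle changes the genus of the level by at most
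$1$. So every level of the resulting handle decomposition of $M$ has
genus at most $C(n+1)$.

For the last assertion, generators of the augmentation ideal give a
presentation of $\C$ with $b=1$ and $a=d(M)$.
\end{proof}

\begin{thm}\label{thm:genus}
There is a constant $C$ such that every closed orientable irreducible
non-Haken $3$-manifold $M$ satisfies
\[d(M)\leq g(M)\leq C\,d(M).\]
\end{thm}

\begin{proof}
If $g_1,\dots,g_r$ generate $\pi_1(M)$, then the elements $g_i-1$
generate the augmentation ideal. This gives the first inequality. For
hyperbolic $M$, the second follows from Theorems \ref{thm:ST} and
\ref{thm:main}. Otherwise, by geometrization, $M$ is Seifert fibered
over the sphere with at most three exceptional fibers, and $g(M)\leq2$.
In that case either $d(M)\geq1$ or $M=S^3$.
\end{proof}

The least number of critical points of a Morse function on $M$ is
$2g(M)+2$.

\begin{cor}\label{cor:arnold}
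There is a constant $c>0$ with the following property. Let $M$ be a
closed orientable irreducible non-Haken $3$-manifold. Let
$L\subset T^*M$ be Hamiltonian isotopic to the zero section and
transverse to it. Then $L$ meets the zero section in at least
$c\,(2g(M)+2)$ points.
\end{cor}

\begin{proof}
By \cite{Si}, the intersection points correspond to the critical points
of a Morse function on $M\times\mathbb R^m$, for some $m$, that is a
nondegenerate quadratic form at infinity. There is at least one, which
settles the case $g(M)\leq2$. So suppose that $M$ is hyperbolic. The
Morse complex on the universal cover is a finite free complex $F_*$ over
$\C G$ with one generator for each critical point. After a shift of
degrees it has the homology of $\mathbb H^3$; see \cite{Da}. That is,
$H_0=\C$ and all other homology vanishes.

Let $Z_0\subset F_0$ be the module of cycles, and put
$Q=F_{-1}\oplus F_{-3}\oplus\cdots$. The exact sequence
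$0\to Z_0\to F_0\to F_{-1}\to\cdots\to0$ splits, so
$Z_0\oplus Q\cong F_0\oplus F_{-2}\oplus\cdots$ is free. Therefore
\[F_1\oplus Q\to Z_0\oplus Q\to\C\to0\]
is a presentation. In it $b\geq1$, and $a$ is at most the number of
intersection points. Apply Theorems \ref{thm:ST} and \ref{thm:main}.
\end{proof}

We return to general coefficients.

\begin{thm}\label{thm:module}
There is a constant $c>0$ with the following property. Let $M$ be a
closed orientable hyperbolic $3$-manifold, and let $V$ be a nonzero
finite dimensional unitary representation of $\pi_1(M)$. If $V$ has a
presentation with $b$ generators and $a$ relations, then
\[a-b\geq c\,\min\{\lambda(V),1\}\,\dim(V)\,\vol(M).\]
\end{thm}

\begin{proof}
Choose $t$ so that $v=u_t-\frac12$ is orthogonal to the constant
$1\in\mathcal E$. Since $v^2=\frac14-(u_t-u_t^2)$, Proposition
\ref{prop:path} gives
\[\|v\|^2\geq\tfrac14\dim(V)\,\mu(Y)-Cn.\]
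Fix a smooth compactly supported probability density $\psi$ on $\G$ that
is invariant under left multiplication by the stabilizer of $o$. Put
$v'=\int\psi(k)\,kv\,d\mu(k)$. Then $v'$ is a smooth section of the flat
bundle $\End(V)$ over $M$, and it is orthogonal to the identity section.

By Proposition \ref{prop:path}, $\|v'-v\|^2\leq Cn$. The derivative of
$v'$ along a fixed element of the Lie algebra has the form
$\int\psi'(k)(kv-v)\,d\mu(k)$, where $\psi'$ is a derivative of $\psi$
and has integral zero. So $\|\nabla v'\|^2\leq Cn$, and hence
$\lambda(V)\|v'\|^2\leq Cn$. These inequalities together give
$\min\{\lambda(V),1\}\dim(V)\,\mu(Y)\leq Cn$.
\end{proof}

\begin{cor}\label{cor:congruence}
Let $M_1$ be a closed orientable arithmetic hyperbolic $3$-manifold.
There is a constant $c>0$, depending on $M_1$, with the following
property. Let $M$ be a congruence cover of $M_1$, and let $V$ be an
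irreducible complex representation of $\pi_1(M)$ whose kernel is a
congruence subgroup. Then every presentation of $V$ satisfies
\[a-b\geq c\,\dim(V)\,\vol(M).\]
In particular, a left ideal with quotient $V$ needs at least this many
generators, and $d(M)\geq c\,\vol(M)$.
\end{cor}

\begin{proof}
The first positive eigenvalues of the congruence covers of $M_1$ have a
common positive lower bound \cite{Cl}. The representation $V$ has finite
image, so it is unitary. Let $M'$ be the cover corresponding to its
kernel. A section of $\End(V)$ orthogonal to the identity lifts to an
$\End(V)$-valued function on $M'$. The mean of this function is
invariant and has trace zero, so it vanishes by Schur's lemma. Hence
$\lambda(V)\geq\lambda_1(M')$, and Theorem \ref{thm:module} applies.
\end{proof}

\begin{rem}
The order of growth in Corollary \ref{cor:congruence} is optimal. If
$\pi_1(M)$ has rank $r$, then $V$ has a presentation with $b=\dim(V)$
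and $a=r\dim(V)$, and $r$ is at most linear in the degree of the cover.
The spectral gap cannot be dropped from Theorem \ref{thm:module}. The
cyclic covers of a hyperbolic surface bundle that are dual to the fiber
have bounded rank and unbounded volume.
\end{rem}

\begin{rem}
For a Haken manifold the Main Theorem bounds the genus of each level but
not the number of levels. So we do not prove that $g(M)\leq C\,d(M)$ in
that case. Nor does Theorem \ref{thm:genus} decide whether $d(M)$, the
rank and the genus are equal for all non-Haken hyperbolic manifolds.
Finally, the proof of Lemma \ref{lem:comm} uses positivity of the trace,
so the argument gives nothing for group algebras in positive
characteristic.
\end{rem}

\end{document}
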